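\documentclass{amsart}
\usepackage{amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\DeclareMathOperator{\MinVol}{MinVol}
\DeclareMathOperator{\Vol}{Vol}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\Ric}{Ric}
\newcommand{\CPb}{\overline{\mathbb{CP}}{}^2}

\begin{document}

\title{On the minimal volume of Einstein 4-manifolds and complex surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the minimal volume of a closed Einstein 4-manifold is comparable, with universal constants, to its Euler characteristic. The same holds for compact complex surfaces of nonnegative Kodaira dimension. This settles a conjecture of Song. No assumption is made on the volume, the diameter or the sign of the Einstein constant.
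\end{abstract}

\maketitle

\section{Introduction}

The minimal volume of a closed manifold, introduced by Gromov \cite{G}, is the infimum of the volumes of its metrics with sectional curvature between $-1$ and $1$. On an Einstein 4-manifold the Chern--Gauss--Bonnet formula controls the $L^2$ norm of the curvature, but it gives no pointwise bound. Song \cite{S} showed nevertheless that the Euler characteristic bounds a weaker invariant, the essential minimal volume, in which the collapsed part of a metric is not counted. He conjectured that
$$
C^{-1}\chi(M)\le \MinVol(M)\le C\chi(M)
$$
for a universal constant $C$, whenever $M$ is a closed Einstein 4-manifold or a compact complex surface of nonnegative Kodaira dimension. The purpose of this note is to prove both parts of this conjecture.

In section 1 we use the $\epsilon$-regularity theorem of Cheeger and Tian \cite{CT} to confine the blow-up of curvature to a finite set. In section 2 we construct an exhaustion function on the complement of this set, and with it a conformal metric of bounded curvature. The main estimate says that all the volume of this metric, except for an amount $C\chi(M)$, lies in necks whose cross sections are almost round. It rests on the \emph{relative} variation of the Bishop--Gromov volume ratio, and for this reason it applies equally to collapsed and noncollapsed regions. In section 3 we shorten the necks, with bounds independent of their fundamental groups, and obtain the Einstein case. Complex surfaces are treated in section 4, where we also determine the order of magnitude of the minimal volume of every compact complex surface not of class VII.

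The decomposition of a noncollapsed manifold along long necks goes back to Anderson and Cheeger \cite{AC} and to Cheeger and Naber \cite{CN}. The proof in \cite{S} combines the latter work with the collapsing theory of \cite{CFG}. Minimal volumes of complex surfaces defined by scalar or Ricci curvature were studied by LeBrun \cite{L}.

\section{Minimal volume and Einstein 4-manifolds}

We begin with the definitions and the two earlier results on which our discussion rests. The letters $C$, $c$ and $C_j$ denote positive universal constants, which may change from line to line. For a closed 4-manifold $M$,
$$
\MinVol(M)=\inf\{\Vol(M,g):\ |\sec_g|\le 1\}.
$$
By scaling, a metric with $|\Rm|\le C$ and volume $v$ shows that $\MinVol(M)\le Cv$. The Chern--Gauss--Bonnet formula, and the signature formula when $M$ is oriented, give
\begin{equation}\label{lower}
|\chi(M)|\le C\MinVol(M),\qquad |\tau(M)|\le C\MinVol(M).
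\end{equation}
If one counts only the volume of the set where the injectivity radius exceeds $\delta$, takes the infimum, and lets $\delta\to0$, one obtains the essential minimal volume. It is at most $\MinVol(M)$.

\begin{theorem}[\cite{S}]
If $M$ is a closed Einstein 4-manifold or a compact complex surface of nonnegative Kodaira dimension, its essential minimal volume lies between $C^{-1}\chi(M)$ and $C\chi(M)$.
\end{theorem}

This theorem is contained in our results and will not be used. The following one is our main tool.

\begin{theorem}[{\cite[Theorem 0.8]{CT}}]\label{ct}
There are constants $\epsilon_0,c_0>0$ with the following property. Let $B_r(x)$, $r\le1$, be a ball with compact closure in a 4-manifold with $\Ric=\lambda g$, $|\lambda|\le3$. If $\int_{B_r(x)}|\Rm|^2dv\le\epsilon_0$, then $|\Rm|\le c_0r^{-2}$ on $B_{r/2}(x)$.
\end{theorem}

In view of section 4 we work with slightly more general spaces than closed manifolds. Throughout, $(X,g)$ is a connected complete 4-dimensional Riemannian orbifold with a finite, possibly empty, singular set $S$, such that
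$$
\Ric=\lambda g,\quad |\lambda|\le 3,\qquad \sup_X|\Rm|<\infty,\qquad E(X)=\int_X|\Rm|^2dv<\infty .
$$
No constant will depend on $\sup|\Rm|$. When $X$ is a closed manifold, the Chern--Gauss--Bonnet formula reads
\begin{equation}\label{gb}
E(X)=32\pi^2\chi(X).
\end{equation}
The Laplacian and volume comparison theorems hold on $X$. Thus, if $V(r)$ is the volume of a ball of radius $r$ in hyperbolic 4-space, the ratio
$$
\theta(p,r)=\Vol B_r(p)/V(r)
$$
is nonincreasing in $r$ and at most $1$.

For a finite set $P\subset X$ put $\rho=\min\{1,d(\cdot,P)\}$, and let $B_2(P)$ be the open $2$-neighborhood of $P$. We call $P$ \emph{admissible} if it contains $S$ and
\begin{equation}\label{adm}
|\Rm|\le 16c_0\,\rho^{-2}\quad\text{on } X\setminus P.
\end{equation}
An admissible set remains admissible when finitely many points are added.

\begin{lemma}\label{points}
There is an admissible set $P$ with $|P|\le |S|+E(X)/\epsilon_0$. Each point of $P\setminus S$ is the center of a ball of radius less than $1$ on which $\int|\Rm|^2dv=\epsilon_0$.
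\end{lemma}

\begin{proof}
For $x\notin S$ let $e(x)$ be the largest $r\le\min\{1,d(x,S)\}$ with $\int_{B_r(x)}|\Rm|^2dv\le\epsilon_0$. Consider the family of balls $B_{e(x)}(x)$ with $e(x)<\min\{1,d(x,S)\}$. On each of them the integral equals $\epsilon_0$. Their radii have a positive lower bound, since the curvature is bounded.

Select balls from this family one at a time. At each step, among the balls disjoint from those already selected, take one whose radius is at most twice the infimum. The process stops after at most $E(X)/\epsilon_0$ steps. Let $P$ consist of $S$ and the selected centers.

Every ball $B_{e(x)}(x)$ of the family meets a selected ball, and the first one it meets has radius at most $2e(x)$. Hence $d(x,P)\le 3e(x)$. It follows that $e\ge\rho/3$ on all of $X\setminus P$. Theorem \ref{ct} with $r=\rho(x)/4$ now gives \eqref{adm}.
\end{proof}

Since we have no bound on the injectivity radius, local computations will be made in tangent spaces. Let $\tilde B_r(x)\subset T_xX$ be the ball of radius $r$, with the metric $\exp_x^*g$. By \eqref{adm} and interior regularity for the Einstein equation,
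\begin{equation}\label{higher}
|\nabla^j\Rm|\le C_j\rho^{-2-j}.
\end{equation}
We can therefore fix a universal $a\in(0,1/100)$ such that $\exp_x$ is a local diffeomorphism on $\tilde B_{10a\rho(x)}(x)$, and such that the metrics on these balls, rescaled to unit radius, are $C^2$-close to the Euclidean metric and uniformly bounded in every $C^j$.

\section{An exhaustion function and the volume outside its necks}

In this section $P$ is a nonempty admissible set. We first smooth $\rho^2$ in a way that leaves the function $|x|^2$ on $\mathbb R^4$ unchanged.

Fix a smooth radial probability density $\kappa$ supported in the unit ball of $\mathbb R^4$, and put $\kappa_2=\int|v|^2\kappa(v)\,dv$. As in \cite{GW}, set
$$
(M_\sigma u)(x)=\int_{T_xX}u\big(\exp_x(\sigma(x)v)\big)\kappa(v)\,dv .
$$
Suppose that $c\rho\le\sigma\le a\rho$ and $|\nabla^j\sigma|\le C_j\rho^{1-j}$ near $x$. The operator $M_\sigma$ commutes with local isometries, and on the tangent ball at $x$ it is integration against a smooth kernel with uniform bounds at scale $\rho(x)$. Thus
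\begin{equation}\label{moll}
|\nabla^jM_\sigma u|(x)\le C_j\rho(x)^{-j}\sup_{B_{2a\rho(x)}(x)}|u|.
\end{equation}

Take a maximal disjoint family of balls $B_{a\rho_i/4}(x_i)$ in $X\setminus P$, where $\rho_i=\rho(x_i)$. The balls $B_{a\rho_i}(x_i)$ cover $X\setminus P$, and by volume comparison the balls $B_{4a\rho_i}(x_i)$ have bounded overlap. Applying $M_{a\rho_i/2}$ to the characteristic function of $B_{2a\rho_i}(x_i)$, we get a smooth function $\phi_i\ge 0$ which equals $1$ on $B_{a\rho_i}(x_i)$ and is supported in $B_{3a\rho_i}(x_i)$. Define
\begin{equation}\label{deff}
\sigma=\frac a2\,\frac{\sum\rho_i\phi_i}{\sum\phi_i},\qquad f=M_\sigma(\rho^2)-\kappa_2\sigma^2,
\end{equation}
and, on $X\setminus P$,
$$
\hat g=f^{-1}g,\qquad t=-\tfrac12\log f .
$$

\begin{lemma}\label{bounds}
We have $\rho^2/2\le f\le2\rho^2$, and $f$ is a universal constant outside $B_2(P)$. The metric $\hat g$ is complete. Its curvature, the form $dt$, and all their covariant derivatives are bounded in $\hat g$ by universal constants.
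\end{lemma}

\begin{proof}
Since $\rho$ is $1$-Lipschitz, $a\rho/4\le\sigma\le a\rho$, and so
$$
(1-a)^2-a^2\le f/\rho^2\le(1+a)^2 .
$$
Outside $B_2(P)$ we have $f=1-\kappa_2a^2/4$. Applying \eqref{moll} twice gives $|\nabla^j\sigma|\le C_j\rho^{1-j}$ and then $|\nabla^jf|\le C_j\rho^{2-j}$. The bounds follow from \eqref{higher} and the formulas for a conformal change of metric. The metric $\hat g$ is complete because $\hat g\ge g/2$ and $\log\rho$ is $2$-Lipschitz in $\hat g$.
\end{proof}

On a flat cone $\mathbb R^4/\Gamma$ with $f=|x|^2$, the metric $\hat g$ is the round cylinder $dt^2+g_{S^3/\Gamma}$. Let $\eta\in(0,1/4)$ be a universal constant, to be fixed in Lemma \ref{round} using only the bounds of Lemma \ref{bounds}. We call $y$ a \emph{neck point} if $|dt|_{\hat g}>1/2$ at $y$, and the level set of $t$ through $y$, with the metric induced by $\hat g$, has all its sectional curvatures at $y$ in $(1-\eta,1+\eta)$. This is an open condition. Let $G$ be the set of points $x$ such that the $\hat g$-ball of radius $30$ about $x$ consists of neck points.

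The next lemma is a form of the principle of Cheeger and Colding \cite{CC} that volume cones are metric cones. The curvature bound allows a direct proof.

\begin{lemma}\label{cone}
There is a universal constant $A\ge10$ with the following property. Let $p\in P$ and $0<s\le A^{-2}$, and assume that
\begin{enumerate}
\item[(i)] no $q\in P$ satisfies $s/A\le d(p,q)\le As$;
\item[(ii)] $\theta(p,As)\ge(1-A^{-1})\,\theta(p,s/A)$.
\end{enumerate}
Then every $x$ with $s\le d(x,p)\le5s$ belongs to $G$.
\end{lemma}

\begin{proof}
Otherwise there is a sequence of counterexamples with $A\to\infty$. We omit the index. Divide $g$ and $f$ by $s^2$, and $\rho$ and $\sigma$ by $s$. This changes neither $\hat g$ nor $dt$, and the new Einstein constants tend to zero. Write $d=d(\cdot,p)$. By (i), $\rho-d\to0$ uniformly where $d$ is bounded. By (ii),
\begin{equation}\label{ratio}
\Vol B_r(p)/\Vol B_1(p)\to r^4
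\end{equation}
locally uniformly in $r>0$.

There is a point $y$, within $\hat g$-distance $30$ of $x$, which is not a neck point. Since $\log\rho$ is $2$-Lipschitz in $\hat g$, we have $L^{-1}\le\rho(y)\le d(y)\le L$ for a universal $L$. By Laplacian comparison there are numbers $\epsilon\to0$ such that
$$
\nu=(8+\epsilon)\,dv-\Delta d^2
$$
is a nonnegative measure on $\{1/(4L)<d<4L\}$. Take a smooth $\varphi\ge0$ with compact support in $(1/(4L),4L)$ and equal to $1$ on $[1/(2L),2L]$. Integration by parts and \eqref{ratio} give
$$
\frac{\int\varphi(d)\,d\nu}{\Vol B_1(p)}
=\frac{\int\big((8+\epsilon)\varphi(d)+2d\,\varphi'(d)\big)dv}{\Vol B_1(p)}
\longrightarrow 8\int_0^\infty(r^4\varphi)'\,dr=0 .
$$
Now put $r=2a\rho(y)$ and $B=B_r(y)$. Volume comparison gives $\Vol B\ge c\Vol B_1(p)$, so $\nu(B)/\Vol B\to0$.

We transfer this to the tangent ball. Any two points $z,z'\in B$ are joined by a path of length less than $2r$. Its lifts starting at distinct preimages of $z$ in $\tilde B_r(y)$ end at distinct preimages of $z'$ in $\tilde B_{3r}(y)$. Integrating over $z'$, we see that $z$ has at most $\Vol\tilde B_{3r}(y)/\Vol B$ preimages in $\tilde B_r(y)$. Hence the total mass of the pull-back of $\nu$ to $\tilde B_r(y)$ tends to zero.

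Pass to a subsequence along which the metrics on these tangent balls converge smoothly to a Ricci-flat metric $g_\infty$, and the pull-backs of $d^2$ and $\rho^2$ converge uniformly to a function $u>0$. Then $\Delta u=8$ in the sense of distributions, so $u$ is smooth. The function $\sqrt u$ is $1$-Lipschitz, and it decreases at unit rate along some geodesic issuing from any given point, because $d$ has these properties. Thus $|\nabla u|^2=4u$. Bochner's formula gives
$$
|\nabla^2u|^2=\tfrac12\Delta|\nabla u|^2=16=\tfrac14(\Delta u)^2,
$$
and therefore $\nabla^2u=2g_\infty$.

It follows that $\nabla u$ annihilates the curvature tensor. The latter is then a Ricci-flat algebraic curvature tensor on a 3-dimensional space, and so it vanishes. Hence $g_\infty$ is flat and $u=|x|^2$ in suitable local Euclidean coordinates.

Finally, $u(\exp_z w)=u(z)+du(w)+|w|^2$. By \eqref{deff} the pull-backs of $f$ converge to $u$ near the origin, first uniformly and then, by the bounds on their derivatives, smoothly. So $\hat g$ and $dt$ converge there to those of the round cylinder. This makes $y$ a neck point far along the sequence, a contradiction.
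\end{proof}

\begin{proposition}\label{volume}
$\Vol_{\hat g}\big(B_2(P)\setminus(P\cup G)\big)\le C|P|$.
\end{proposition}

\begin{proof}
Choose sets $P_0\subset P_1\subset\cdots\subset P$, where $P_k$ is maximal among subsets whose points are at least $2^{-k}$ apart. Fix an integer $m$ with $2^m\ge4A$. The part of $B_2(P)$ where $\rho\ge2^{2-2m}$ has $\hat g$-volume at most $C|P|$.

Every other point $x$ of $B_2(P)\setminus P$ satisfies $2s\le\rho(x)<4s$ for some $s=2^{-k}$ with $k\ge2m$. It then lies in one of the sets
$$
U_{p,k}=\{x:\ \rho(x)\ge2s,\ d(x,p)\le5s\},\qquad p\in P_k .
$$
By Lemma \ref{bounds} and the monotonicity of $\theta$,
\begin{equation}\label{piece}
\Vol_{\hat g}U_{p,k}\le C\,\theta(p,s/A)\le C.
\end{equation}
By Lemma \ref{cone}, $U_{p,k}\subset G$ unless (i) or (ii) fails for the pair $(p,k)$.

If (ii) fails, then
$$
\theta(p,s/A)\le A\big(\theta(p,s/A)-\theta(p,As)\big).
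$$
The intervals $[2^{-k}/A,\,2^{-k}A]$ have multiplicity at most $2m$, and $\theta(p,\cdot)$ has total variation at most $1$. So for each $p$ the sum of $\theta(p,2^{-k}/A)$ over these $k$ is at most $2mA$. By \eqref{piece}, such pairs contribute at most $C|P|$.

It remains to show that (i) fails for at most $C|P|$ pairs. Suppose $s/A\le d(p,q)\le As$ with $q\in P$, and take $q'\in P_{k+m}$ with $d(q,q')<2^{-m}s$. Then $0<d(p,q')<2As<2^{m-k}$, so $p$ and $q'$ do not both lie in $P_{k-m}$. One of them is therefore a point
$$
z\in P_{k+m}\setminus P_{k-m}\quad\text{with}\quad d(z,p)<2As .
$$
Charge the pair $(p,k)$ to $z$. Since the sets $P_k$ are nested, a given $z$ is charged for at most $2m$ values of $k$. For each of these, volume comparison allows at most $C$ points of $P_k$ within distance $2As$ of $z$. This proves the proposition.
\end{proof}

We remark that the argument gives no bound on the number of scales at which (ii) fails. What is bounded is their total volume, which is all that the minimal volume requires.

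\section{Minimal volume of Einstein manifolds}

We now shorten the necks. Their cross sections may be arbitrarily collapsed, so we need to compare them with space forms uniformly in the fundamental group. Equivariant pinching results of this kind go back to \cite{GKR}. We give a proof of the version for families that we need.

Call a compact connected component of a level set of $t$ a \emph{slice} if it consists of neck points. By Lemma \ref{bounds} and the inequality $|dt|_{\hat g}>1/2$, the induced metric on a slice satisfies
\begin{equation}\label{slice}
|\sec-1|<\eta,\qquad |\nabla^j\Rm|\le C_j\quad(j\ge 1),
\end{equation}
with $C_j$ independent of $\eta$. Let $g_0$ denote the round metric of curvature $1$.

\begin{lemma}\label{round}
There is a universal $\eta\in(0,1/4)$ with the following property. Let $h_t$, for $t$ in an interval, be a smooth family of metrics satisfying \eqref{slice} on a closed connected 3-manifold $\Sigma$. Then there are a space form $S^3/\Gamma$ and a smooth family of diffeomorphisms $\Phi_t:\Sigma\to S^3/\Gamma$ such that
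$$
\|\Phi_t^*g_0-h_t\|_{C^2(h_t)}\le\tfrac12 .
$$
\end{lemma}

\begin{proof}
The universal cover $\tilde\Sigma$ is compact, and $\Gamma=\pi_1(\Sigma)$ is finite. The lifted metrics are strictly quarter-pinched, so their injectivity radius is at least $\pi/\sqrt{1+\eta}$ by Klingenberg's theorem \cite{Kl}. By Cheeger--Gromov compactness, if $\eta$ is small then each of them is, up to a diffeomorphism, as close to the unit sphere as we wish in any fixed $C^j$ norm.

The spectrum of the unit sphere begins with $0$, then $3$ with multiplicity four, then $8$. So for small $\eta$ the Laplacian of $(\tilde\Sigma,h_t)$ has exactly four eigenvalues in $[1,5]$, all near $3$. The sum $\mathcal E_t$ of their eigenspaces depends smoothly on $t$. Any $L^2$-orthonormal basis $u=(u_1,\dots,u_4)$ of $\mathcal E_t$ is $C^3$-close to a fixed multiple of a system of orthogonal linear coordinates on the sphere. Hence $u/|u|:\tilde\Sigma\to S^3$ is a diffeomorphism satisfying the required estimate.

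The spaces $\mathcal E_t$ form a Euclidean vector bundle over the interval, on whose fibers $\Gamma$ acts orthogonally. Average a metric connection over $\Gamma$, and take a parallel orthonormal frame $u(t)$. In this frame $\Gamma$ acts by matrices independent of $t$. The maps $u(t)/|u(t)|$ are thus equivariant for one fixed representation $\Gamma\to O(4)$, and they descend to the maps $\Phi_t$.
\end{proof}

\begin{proposition}\label{main}
Let $P$ be a nonempty admissible set. At each $p\in P$ fix an orbifold chart $x$, centered at $p$, in which the local group $\Gamma_p$ acts linearly and $g_{ij}(0)=\delta_{ij}$. Then there are disjoint neighborhoods $D_p=\{|x|<\epsilon\}/\Gamma_p$ and a metric $g'$ on $X\setminus P$ such that
\begin{enumerate}
\item[(a)] $|\Rm_{g'}|\le C$;
\item[(b)] $g'=|x|^{-2}dx^2$ on a neighborhood of $\overline D_p\setminus\{p\}$;
\item[(c)] outside $B_2(P)$, $g'$ is a universal constant multiple of $g$;
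\item[(d)] $\Vol_{g'}\big(B_2(P)\setminus\bigcup D_p\big)\le C|P|$.
\end{enumerate}
\end{proposition}

\begin{proof}
Norms and distances refer to $\hat g$. Move a slice $\Sigma$ by the flow of $\nabla t/|\nabla t|^2$, in both directions, for as long as it consists of neck points. It sweeps out an open set $\Sigma\times(\alpha,\beta)$, with second coordinate $t$, which we call a neck. Each $\Sigma\times\{t\}$ is a slice, so two necks are equal or disjoint. All necks lie in $B_2(P)$, and $\alpha$ is finite.

If $x\in G$, the level set through $x$ has sectional curvature greater than $3/4$ up to intrinsic distance $5$ from $x$. By the Bonnet--Myers argument its component lies within intrinsic distance $4$ of $x$, and so it is a slice. The flow has speed less than $2$. Therefore $x$ lies in a neck with
\begin{equation}\label{deep}
\alpha\le t(x)-10,\qquad \beta\ge t(x)+10 .
\end{equation}

Fix a large number $T$ and replace each $\beta$ by $\min\{\beta,T\}$. We modify every neck which still has $\beta-\alpha\ge10$. Let $h_t$ be the metrics on its slices, and let $\Phi_t$ be given by Lemma \ref{round}. Put
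$$
I_-=[\alpha+1,\alpha+2],\qquad I_+=[\beta-2,\beta-1].
$$
Choose a smooth map $b:[\alpha+1,\beta-1]\to[\alpha+2,\beta-2]$ equal to $\alpha+2$ on $I_-$ and to $\beta-2$ on $I_+$. Choose also a diffeomorphism $\zeta:[\alpha+1,\beta-1]\to[0,4]$ with $\zeta'=1$ on $I_-\cup I_+$. Let $g_1$ be the pull-back of the product metric under the diffeomorphism
$$
\Sigma\times[\alpha+1,\beta-1]\to (S^3/\Gamma)\times[0,4],\qquad (y,t)\mapsto\big(\Phi_{b(t)}(y),\zeta(t)\big).
$$
Whatever the derivatives of $b$ and $\zeta$ may be, $g_1$ is isometric to a round cylinder of length $4$.

On $\Sigma\times I_-$ we have $g_1=dt^2+\Phi_{\alpha+2}^*g_0$. By Lemma \ref{bounds}, the flow defining the product structure has uniformly bounded derivatives for times at most $1$. Together with Lemma \ref{round}, this gives
\begin{equation}\label{compare}
C^{-1}\hat g\le g_1\le C\hat g,\qquad |\nabla g_1|+|\nabla^2g_1|\le C
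\end{equation}
on $\Sigma\times I_-$, and in the same way on $\Sigma\times I_+$. Replace $\hat g$ by $(1-\psi(t))\hat g+\psi(t)g_1$. Here $\psi$ is a cutoff function with bounded first and second derivatives, supported in $(\alpha+1,\beta-1)$ and equal to $1$ on $[\alpha+2,\beta-2]$.

By \eqref{compare} the new metric has bounded curvature. Each slice has volume comparable to $\Vol(S^3/\Gamma)$, so the new volume of $\Sigma\times[\alpha+1,\beta-1]$ is at most
\begin{equation}\label{cost}
C\Vol(S^3/\Gamma)\le C\Vol_{\hat g}\big(\Sigma\times(\alpha,\alpha+1)\big).
\end{equation}
The modified regions lie in a compact set and are a definite distance apart, so there are finitely many of them.

We add up the volumes. By \eqref{deep} the collars $\Sigma\times(\alpha,\alpha+1)$ do not meet $G$, and they are pairwise disjoint. So \eqref{cost} and Proposition \ref{volume} bound the total new volume of the modified regions by $C|P|$. Again by \eqref{deep}, a point of $B_2(P)\cap\{t\le T+3\}$ outside the modified regions either is not in $G$ or has $t\ge T-1$. The first set has volume at most $C|P|$ by Proposition \ref{volume}. So does the second, since on it $\rho$ is comparable to $e^{-T}$.

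For large $T$, the set $\{t\ge T\}$ lies in arbitrarily small coordinate neighborhoods of the points of $P$. There the metric $|x|^{-2}dx^2$ satisfies \eqref{compare} in place of $g_1$, because $g$ is asymptotically Euclidean at small scales, $f$ is comparable to $\rho^2$, and $|\nabla^jf|_g\le C_j\rho^{2-j}$. Interpolate between the two metrics on $\{T\le t\le T+1\}$, and use $|x|^{-2}dx^2$ beyond. With $\epsilon=e^{-T-2}$ the resulting metric satisfies (a)--(d).
\end{proof}

If $p$ is a smooth point, the half-cylinder $D_p\setminus\{p\}$ can be replaced by a smooth rotationally symmetric metric on $D_p$ of fixed shape. We refer to this as capping $p$. It costs a universal amount of curvature and volume.

Let us say that a closed 4-manifold $M$ has a \emph{model of size} $v\ge1$ if the complement of a coordinate ball carries a metric with $|\Rm|\le C$ and volume at most $Cv$, equal to $|x|^{-2}dx^2$ near the boundary. Capping gives $\MinVol(M)\le Cv$. When $M$ is oriented, we may first attach a chain of $k$ copies of $\CPb$ with two balls removed, each with one fixed metric having round cylindrical collars. This gives
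\begin{equation}\label{blow}
\MinVol(M\#k\CPb)\le C(v+k),\qquad k\ge0 .
\end{equation}

\begin{theorem}\label{einstein}
There is a universal constant $C$ such that every closed connected 4-manifold $M$ admitting an Einstein metric satisfies
$$
C^{-1}\chi(M)\le\MinVol(M)\le C\chi(M).
$$
Moreover, $M$ has a model of size $\chi(M)+1$.
\end{theorem}

\begin{proof}
If $\lambda\ne0$, scale the metric so that $|\lambda|=3$. Then $|\Rm|^2\ge24$, and $\Vol(M,g)\le C\chi(M)$ by \eqref{gb}. If $\lambda=0$, scale it to have volume $1$.

Take the set $P$ of Lemma \ref{points} and add one point $p_0$, so that $|P|\le C\chi(M)+1$. Apply Proposition \ref{main} and cap all points of $P$ except $p_0$. This is a model of size $\chi(M)+1$, which proves the upper bound when $\chi(M)\ge1$. Otherwise \eqref{gb} shows that $\chi(M)=0$ and $g$ is flat, so $\MinVol(M)=0$. The lower bound is \eqref{lower}.
\end{proof}

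\section{Minimal volume of complex surfaces}

For the classification of compact complex surfaces and their basic properties we refer to \cite{BHPV}. In view of \eqref{blow}, our task is to find models for the minimal surfaces.

\begin{lemma}\label{general}
A minimal surface $Y$ of general type has a model of size $\chi(Y)$.
\end{lemma}

\begin{proof}
The canonical model $X$ of $Y$ has a finite set $S$ of singular points of type $\mathbb C^2/\Gamma_p$, with $\Gamma_p\subset SU(2)$. It carries an orbifold K\"ahler--Einstein metric with $\Ric=-3g$ \cite{Ko}. The surface $Y$ is recovered from $X$ by inserting the minimal resolutions $Z_p\to\mathbb C^2/\Gamma_p$.

Each $Z_p$ has a complete Ricci-flat metric which, under the resolution map, differs from the Euclidean metric by $O(|x|^{-4})$, with the corresponding decay of derivatives (\cite{Kr}, \cite[Chapter 8]{J}). The Chern--Gauss--Bonnet formula gives
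$$
\frac{E(X)}{32\pi^2}=\chi(X\setminus S)+\sum_{p\in S}\frac1{|\Gamma_p|},\qquad
\frac{E(Z_p)}{32\pi^2}=\chi(Z_p)-\frac1{|\Gamma_p|}\ge1 .
$$
Hence
\begin{equation}\label{sum}
E(X)+\sum_{p\in S}E(Z_p)=32\pi^2\chi(Y),\qquad |S|\le\chi(Y),\qquad \Vol(X,g)\le C\chi(Y).
\end{equation}

Apply Proposition \ref{main} to $X$, using holomorphic charts at the points of $S$, and using the set of Lemma \ref{points} with one smooth point $p_0$ added. Cap its smooth points other than $p_0$. By \eqref{sum}, the complement of $D_{p_0}\cup\bigcup_{p\in S}D_p$ then has volume at most $C\chi(Y)$.

Next consider $Z_p$. The dilations of $\mathbb C^2$ lift to it. After pulling back by a dilation and rescaling, we may assume that on $\{|x|\ge1/10\}$ the metric is as $C^2$-close to the Euclidean one as we wish, with $\int|\Rm|^2dv<\epsilon_0$, and that $\{|x|\le6\}$ has volume at most $C$. Take the set of Lemma \ref{points} and add a point of the exceptional divisor. The $2$-neighborhood of this set lies in $\{|x|<4\}$.

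Apply Proposition \ref{main}, cap all the points, and interpolate with $|x|^{-2}dx^2$ on $\{4\le|x|\le5\}$. We obtain a metric on $\{|x|\le6\}\subset Z_p$ with $|\Rm|\le C$ and volume at most $CE(Z_p)$. Insert this piece in place of $D_p$ by a dilation, which is an isometry of $|x|^{-2}dx^2$. Doing so for each $p\in S$ produces $Y\setminus D_{p_0}$, and \eqref{sum} gives the volume bound.
\end{proof}

\begin{lemma}\label{elliptic}
A relatively minimal elliptic surface $Y$ has a model of size $\chi(Y)+1$. If $\chi(Y)=0$, then $\MinVol(Y)=0$.
\end{lemma}

\begin{proof}
We use the collapsing construction of Cheeger and Gromov \cite[Section 2]{CG}. Suppose that a compact manifold $W$ is covered by invariant open sets with locally free $T^2$-actions, which agree on overlaps up to automorphisms of $T^2$. Take an invariant metric and multiply it by $\delta^2$ along the orbits, keeping it unchanged on their orthogonal complements. As $\delta\to0$ the curvature stays bounded and the volume is $O(\delta^2)$. After one rescaling, independent of $\delta$, we get metrics with $|\Rm|\le1$ and arbitrarily small volume.

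If $\chi(Y)=0$, all singular fibers of $Y$ are multiples of smooth elliptic curves. The translations of the fibers then define local actions as above on all of $Y$, so $\MinVol(Y)=0$. In this case let $N=T^2\times D^2$ be a neighborhood of a regular fiber, and let $W$ be the closure of its complement.

Otherwise $\chi(Y)=12n$ with $n\ge1$. By the smooth classification of elliptic surfaces (\cite{FM}, \cite[Section 8.3]{GS}), $Y$ is diffeomorphic to the fiber sum of $n$ copies of the rational elliptic surface and a product $T^2\times F$, with $F$ a closed surface, modified by logarithmic transformations of positive multiplicity in the product. Let $N$ be the part coming from the $n$ rational surfaces, and $W$ the rest. The translation action on the product extends to a locally free $T^2$-action on $W$.

In either case $N$, with a coordinate ball removed, is a chain of at most $\chi(Y)+1$ pieces taken from a fixed finite list, glued in a fixed way. Choose metrics on these pieces once and for all, which are products over the unit cubic torus near the boundary tori and equal $|x|^{-2}dx^2$ near the boundary sphere. Identify $\partial N=\partial W=T^2\times S^1$, and let $h$ be the unit cubic metric on it. It remains to find a metric on $W$ with $|\Rm|\le C$ and volume at most $C$ which is a product over $h$ near the boundary.

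Start the collapsing construction from an invariant metric which is such a product near $\partial W$. For small $\delta$ it gives a metric with $|\Rm|\le1$ and volume at most $1$. Near the boundary it is a product over a translation invariant metric $h_1$ on $T^3$, of volume at most $1$.

We join $h_1$ to $h$ by a collar $ds^2+h(s)$, where $h(s)$ is a path of translation invariant metrics. Its curvature is bounded if $h'$ and $h''$ are bounded with respect to $h(s)$. Fix a path $\gamma$ from $h_1$ to $h$, constant near its ends, and slow enough that these bounds are universal. For a small $\omega>0$ proceed in three stages. First shrink $h_1$ to $\omega^2h_1$ homothetically at unit exponential rate, then follow $\omega^2\gamma$, and finally expand $\omega^2h$ to $h$ at unit exponential rate. Each stage is brought smoothly to rest at its ends. The first and last stages have volume at most $C$, independently of $\omega$. The second has volume $O(\omega^3)$. Taking $\omega$ small gives the required metric.
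\end{proof}

\begin{theorem}\label{surfaces}
There is a universal constant $C$ such that every compact complex surface $M$ of nonnegative Kodaira dimension satisfies
$$
C^{-1}\chi(M)\le\MinVol(M)\le C\chi(M).
$$
\end{theorem}

\begin{proof}
Write $M=Y\#k\CPb$ with $Y$ minimal, so that $\chi(M)=\chi(Y)+k$ and $\chi(Y)\ge0$. By the classification, $Y$ is of general type, or elliptic, or a torus, or a K3 surface. The last two admit Einstein metrics. So by Lemmas \ref{general} and \ref{elliptic} and Theorem \ref{einstein}, $Y$ has a model of size $\chi(Y)+1$.

If $\chi(M)\ge1$, the upper bound follows from \eqref{blow}. If $\chi(M)=0$, then $M=Y$ is a torus or an elliptic surface with zero Euler characteristic, and $\MinVol(M)=0$. The lower bound is \eqref{lower}.
\end{proof}

Theorems \ref{einstein} and \ref{surfaces} together are the conjecture of \cite{S}. The hypothesis on the Kodaira dimension cannot be dropped, since a blown-up ruled surface may have $\chi=0$ and $\tau\ne0$. We close by observing that, outside class VII, the signature is the only correction needed.

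\begin{corollary}
If $M$ is a compact complex surface not of class VII, then
$$
C^{-1}\big(|\chi(M)|+|\tau(M)|\big)\le\MinVol(M)\le C\big(|\chi(M)|+|\tau(M)|\big).
$$
\end{corollary}

\begin{proof}
By \eqref{lower} and Theorem \ref{surfaces}, we need only the upper bound for rational and ruled surfaces. The single manifold $\mathbb{CP}^2$ can be absorbed in the constant. The others have the form $M=Y\#k\CPb$, where $Y$ is one of the two oriented $S^2$-bundles over a surface of genus $q$. Then $\chi(M)=4-4q+k$ and $\tau(M)=-k$.

Cutting the base along circles exhibits $Y$ as a chain of $q+2$ pieces from a fixed finite list, so $Y$ has a model of size $q+1$. If $|\chi(M)|+|\tau(M)|\ge1$, then $q+1+k\le C(|\chi(M)|+|\tau(M)|)$, and \eqref{blow} applies.

Otherwise $q=1$ and $k=0$. Then $M=(\mathbb R^2\times S^2)/\mathbb Z^2$, where the generators act on $S^2$ either trivially or by half-turns about two perpendicular axes. Shrinking the flat factor shows that $\MinVol(M)=0$.
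\end{proof}

\end{document}
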